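\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\title[Pluripolar sets propagate by analytic continuation]
{Pluripolar sets propagate by analytic continuation along Brownian paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}

\begin{document}

\begin{abstract}
To every $F_\sigma$ pluripolar set in $\CC^n$ we attach a rule of analytic
continuation along paths, built from one sequence of algebraic functions, and we
prove that this continuation sweeps out the pluripolar hull. We also prove that
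every closed positive $(1,1)$-current on $\PP^n$ carried by a pluripolar set is,
in exactly one way, an average of graphs of limits of algebraic functions along
Brownian paths. These graphs are disjoint.
\end{abstract}

\maketitle

\section{Introduction}

A set $E\subset\CC^n$, $n\ge2$, is \emph{pluripolar} if some plurisubharmonic
function, not identically $-\infty$, equals $-\infty$ on $E$. By Josefson's
theorem \cite{Jo} it does not matter whether this is required locally or globally.
Such a function is often forced to be $-\infty$ on a much larger set, the
\emph{pluripolar hull} of $E$. The familiar cause is analytic continuation. Edlund
and J\"oricke \cite{EJ} found that fine analytic continuation has the same effect,
and their result was extended as follows.

\begin{theorem}[Edigarian, El Marzguioui and Wiegerinck \cite{EEW}]\label{thmEEW}
Let $f:U\to\CC^n$ be finely holomorphic on a fine domain $U\subset\CC$. Then
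$f(U)$ is pluripolar, and it lies in the pluripolar hull of $f(S)$ for every
non-polar $S\subset U$.
\end{theorem}

The natural question is the converse: is all propagation caused by some kind of
analytic continuation? For graphs of holomorphic functions it was raised in
\cite{EJ,EEW}; see also \cite{EW03,EW04,Wi}. For general sets, finely holomorphic
curves do not suffice. Building on examples of Wermer \cite{We} and Levenberg
\cite{Le}, Edlund and El Marzguioui \cite{EE} constructed a non-trivial hull which
contains no such curve.

Along a Brownian path, and for a positive time, a finely holomorphic function is a
uniform limit of \emph{rational} functions. We show that if \emph{algebraic}
functions are allowed instead, the converse holds for all $F_\sigma$ pluripolar
sets and in all dimensions.

Write points of $\CC^n$ as $x=(z,w)\in\CC^{n-1}\times\CC$. A projective change of
coordinates, as close to the identity as we wish, puts any $F_\sigma$ pluripolar
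set $E$ in \emph{normal position}. This means that there are polynomials $P_j$,
monic in $w$, which are extremely small on $E$. A point $x=(z,w)\in E$ determines
probability weights on the roots of $P_j(z,\cdot)$, essentially proportional to
the logarithm of the inverse distance to $w$. Given a path $\gamma$ ending at $z$,
we follow these roots back along $\gamma$. If, as $j\to\infty$, the weight
concentrates on branches uniformly close to one function $f$, we call $f$ \emph{the
continuation of $x$ along $\gamma$}. No randomness enters this definition, and $f$
is unique if it exists. Section 2 gives the details. It also recalls conformal
martingales, which play the role of Brownian motion in several variables.

Our main result is the following.

\begin{theorem}\label{thmA}
Let $E$ be an $F_\sigma$ pluripolar subset of a bounded pseudoconvex domain
$\Omega\subset\CC^n$, in normal position.

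(1) Let $X=(Z,W)$ be any conformal martingale. Almost surely, for every $t$ with
$X_t\in E$, the function $W|_{[0,t]}$ is the continuation of $X_t$ along
$Z|_{[0,t]}$.

(2) A point $p$ belongs to the hull $E^*_\Omega$ if and only if some conformal
martingale, started at $p$ and confined to a compact subset of $\Omega$, meets $E$
with positive probability. For such a martingale the graphs of the continuations
in (1) almost surely lie in $E^*_\Omega$.
\end{theorem}

The equivalence in (2) is a probabilistic form of results of Poletsky \cite{Po}
and of Levenberg and Poletsky \cite{LP}. The essential new point is (1): a
martingale can arrive in $E$ only along one fixed analytic continuation of $E$. In
two variables we obtain a statement about ordinary Brownian motion.

\begin{corollary}\label{corA}
Let $n=2$ in Theorem \ref{thmA}, and let $(z_0,w_0)\in E^*_\Omega\setminus E$.
With positive probability, a planar Brownian path $\gamma$ from $z_0$ has the
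following property. For some $t>0$, a point of $E$ over $\gamma(t)$ has a
continuation $f$ along $\gamma|_{[0,t]}$ such that $f(0)=w_0$ and
$(\gamma(s),f(s))\in E^*_\Omega$ for $0\le s\le t$.
\end{corollary}

Our second result concerns closed positive $(1,1)$-currents carried by pluripolar
sets. The pluripolar part of any closed positive $(1,1)$-current is of this kind
\cite{BEGZ}, and it includes the divisorial part in Siu's decomposition \cite{Siu}.
McCleerey \cite{Mc} showed that these currents share many formal properties with
divisors. However, their supports need not contain an analytic disc, see
\cite{DS,Mc}, so they are not laminar in the usual sense. We show that they are
always laminar in a wider sense, and uniquely so.

A \emph{pathwise holomorphic function} at $z_0$ is the limit $f(\gamma,t)$ of a
sequence of algebraic germs at $z_0$ whose analytic continuations converge along
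almost every Brownian path $\gamma$ (Definition \ref{defpath}). In generic
coordinates, a closed positive $(1,1)$-current of mass one on $\PP^n$ has on
$\CC^n$ the potential
\begin{equation}\label{eqpot}
u(z,w)=\int\log|w-\zeta|\,d\mu_z(\zeta),
\end{equation}
where the probability measures $\mu_z$ are its vertical slices (see Section 4).

\begin{theorem}\label{thmB}
Let $T$ be a closed positive $(1,1)$-current of mass one on $\PP^n$ which is
carried by a pluripolar set. For almost every $z_0\in\CC^{n-1}$ there is a
measurable family of pathwise holomorphic functions $f_\xi$ at $z_0$, defined for
$\mu_{z_0}$-almost every $\xi$ and with initial value $\xi$, such that the
following hold.

(1) For almost every Brownian path $\gamma$ from $z_0$ and all $t\ge0$, the map
$\xi\mapsto f_\xi(\gamma,t)$ sends $\mu_{z_0}$ to $\mu_{\gamma(t)}$. Thus
$$
u(\gamma(t),w)=\int\log|w-f_\xi(\gamma,t)|\,d\mu_{z_0}(\xi).
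$$

(2) If $\xi\ne\xi'$, then almost surely $f_\xi(\gamma,t)\ne f_{\xi'}(\gamma,t)$
for all $t$.

(3) Let $(g_\alpha)$ be any measurable family of pathwise holomorphic functions at
$z_0$, indexed by a probability space $(I,\kappa)$, such that
$\alpha\mapsto g_\alpha(\gamma,t)$ sends $\kappa$ to $\mu_{\gamma(t)}$ for almost
every $\gamma$ and all $t$. Then for almost every $\alpha$ we have
$g_\alpha=f_\xi$, where $\xi$ is the initial value of $g_\alpha$.
\end{theorem}

For a divisor, this is the factorization of a polynomial in $w$ into linear factors
whose roots are algebraic functions of $z$.

Both theorems rest on one estimate, Proposition \ref{propkey}. It uses the
subharmonicity of the logarithm of the distance between two branches, which also
underlies Yamaguchi's theorem on transfinite diameters \cite{Ya}. The Brownian
approach to fine holomorphy is due to Debiard and Gaveau \cite{DG} and Lyons
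\cite{Ly}. For earlier links between martingales, analytic discs and pluripolar
sets, see \cite{BS,FO}.

Theorem \ref{thmA} is proved in Section 3 and Theorem \ref{thmB} in Section 4.
Section 5 gives an example and shows that pluripolarity cannot be dropped. In
Section 6 we answer Problem 2 of \cite{EE} and Problem 3 of \cite{EEW}, and state
some open questions.

\section{Preliminaries}

\subsection{Pluripolar hulls}
For a pluripolar subset $E$ of a domain $\Omega$, the hull $E^*_\Omega$ consists of
the points $p\in\Omega$ such that $v(p)=-\infty$ for every plurisubharmonic $v$ on
$\Omega$ with $v|_E=-\infty$.

Let $U$ be an open subset of a domain $D\subset\CC^n$. Denote by $\omega(x,U,D)$
the supremum of the normalized length of $\{\theta:\phi(e^{i\theta})\in U\}$ over
all closed analytic discs $\phi$ in $D$ with $\phi(0)=x$. For compact $K\subset D$
put $\omega(x,K,D)=\lim_k\omega(x,U_k,D)$, where $U_k$ is the $1/k$-neighborhood of
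$K$. We need two known results.

\begin{theorem}\label{thmLP}
1) \cite{Po} The function $-\omega(\cdot,U,D)$ is the largest plurisubharmonic
function on $D$ which is $\le0$ on $D$ and $\le-1$ on $U$.

2) \cite{LP} If $\Omega$ is pseudoconvex and $p\in E^*_\Omega$, there is a domain
$D\Subset\Omega$ containing $p$ such that every negative plurisubharmonic function
on $D$ which is $-\infty$ on $E\cap D$ is $-\infty$ at $p$.
\end{theorem}

In particular, $E^*_{\CC^n}$ is the union of the hulls $(E\cap B)^*_B$ over all
balls $B$. So nothing is lost by taking $\Omega$ bounded in Theorem \ref{thmA}.

\begin{lemma}\label{lemhull}
Let $E$ be an $F_\sigma$ pluripolar subset of a pseudoconvex domain $\Omega$. Then
$p\in E^*_\Omega$ if and only if $\omega(p,K,D)>0$ for some domain $D\Subset\Omega$
and some compact $K\subset E\cap D$.
\end{lemma}

\begin{proof}
Let $v$ be plurisubharmonic on $\Omega$ and $-\infty$ on $E$. We may assume $v\le0$
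on $D$. For each $N$ we have $v<-N$ near $K$, so $v(p)\le-N\omega(p,K,D)$. This
proves sufficiency.

Conversely, take $D$ from Theorem \ref{thmLP} 2) and exhaust $E\cap D$ by
increasing compact sets $K_m$. If all $\omega(p,K_m,D)$ vanish, there are open sets
$V_m\supset K_m$ with $\omega(p,V_m,D)<2^{-m}$. Then
$-1-\sum_m\omega(\cdot,V_m,D)$ is plurisubharmonic, $-\infty$ on $E\cap D$ and
finite at $p$. This is a contradiction.
\end{proof}

\subsection{Conformal martingales}
A \emph{conformal martingale} in $\CC^n$ is a continuous local martingale
$X=(X^1,\dots,X^n)$ such that all products $X^aX^b$ are local martingales.
Filtrations satisfy the usual conditions, and $X_0$ is a fixed point unless we say
otherwise. The following facts are standard; see \cite[Chapters IV--V]{RY} for
1)--4) and \cite{Do} for 5).

\begin{proposition}\label{propM}
1) Brownian motion is a conformal martingale. Holomorphic maps preserve conformal
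martingales, and smooth plurisubharmonic functions turn them into local
submartingales.

2) A conformal martingale $Y$ in $\CC$ is a time-changed planar Brownian motion.
Hence, once it differs from $0$, it almost surely never returns to $0$. If $Y$ is
bounded, then $\Ex(\log|Y_t|\mid\mathcal F_\sigma)\ge\log|Y_\sigma|$ for stopping
times $\sigma\le t$.

3) An almost sure, locally uniform limit of conformal martingales in one filtration
is a conformal martingale.

4) (Section theorem.) If an optional random set of times is non-empty with positive
probability, then some stopping time belongs to it with positive probability.

5) A locally bounded subharmonic function is continuous along almost every Brownian
path.
\end{proposition}

Brownian motion in $\CC^{n-1}$ does not visit a given algebraic hypersurface at
positive times. Hence a holomorphic germ $\zeta$ of an algebraic function at $z_0$
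can be continued along almost every Brownian path $\gamma$ from $z_0$. We write
$\zeta^\gamma(t)$ for the value so obtained at time $t$.

\begin{definition}\label{defpath}
A function $f(\gamma,t)$ is \emph{pathwise holomorphic} at $z_0$ if there are
holomorphic germs $\zeta_j$ of algebraic functions at $z_0$ such that, for almost
every Brownian path $\gamma$ from $z_0$, $\zeta_j^\gamma\to f(\gamma,\cdot)$
locally uniformly on $[0,\infty)$. Functions which agree for almost every $\gamma$
are identified.
\end{definition}

By Proposition \ref{propM} 1) and 3), $(\gamma(t),f(\gamma,t))$ is then a conformal
martingale.

\subsection{Continuation along paths}
A polynomial $P(z,w)$ of total degree $d\ge1$ is \emph{monic} if the coefficient of
$w^d$ is $1$.

\begin{definition}\label{defnormal}
A set $E\subset\CC^n$ is in \emph{normal position} if there are increasing compact
sets $K_j$ with union $E$, monic polynomials $P_j$ of degree $d_j$ and a constant
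$A$ such that
$$
|P_j(x)|\le\bigl(A(1+|x|)\bigr)^{d_j}\ \text{ on }\CC^n,\qquad
K_j\subset O_j:=\{|P_j|<\exp(-2^jd_j)\}.
$$
\end{definition}

By Jensen's formula, the roots $\zeta_i$ of $P_j(z,\cdot)$ then satisfy
\begin{equation}\label{eqJensen}
\frac1{d_j}\sum_i\log^+|\zeta_i|\le\log\bigl(A(2+|z|)\bigr).
\end{equation}
A plurisubharmonic function $h$ on $\CC^{n+1}$ is \emph{logarithmically
homogeneous} if $h(\lambda y)=h(y)+\log|\lambda|$. Put
$e=(0,\dots,0,1)\in\CC^{n+1}$.

\begin{lemma}\label{lemnormal}
If $h$ is logarithmically homogeneous and $h(e)>-\infty$, then every $F_\sigma$
subset $E$ of $\{x:h(1,x)=-\infty\}$ is in normal position.
\end{lemma}

\begin{proof}
Normalize so that $h(y)\le\log|y|$, and fix $r>0$ with $\log r<h(e)$. Exhaust $E$
by increasing compact sets $K_j$. On the balanced compact set
$$
L=\{|y|\le r\}\cup\{\lambda(1,x):x\in K_j,\ |\lambda|\le\exp(2^j)\}
$$
we have $h\le\log r$. So $e$ lies outside the plurisubharmonic hull of $L$, which
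is its polynomial hull. Since $L$ is balanced, there is a homogeneous polynomial
$H$ with $H(e)=1>\max_L|H|$. Take $P_j=H(1,\cdot)$ and $A=1/r$.
\end{proof}

Every pluripolar set lies in the $-\infty$ locus of a plurisubharmonic function of
logarithmic growth \cite[Chapter 5]{Kl}. Hence it lies in
$\{h(1,\cdot)=-\infty\}$ for some logarithmically homogeneous $h\not\equiv-\infty$.
The points where $h$ is finite are dense, and a linear map close to the identity
takes one of them to $e$. This gives the change of coordinates announced in the
introduction. It can be chosen biholomorphic near the closure of a given bounded
domain $\Omega$, and then it preserves hulls relative to $\Omega$.

For monic $P$, let $N_P(z)$ be the number of distinct roots of $P(z,\cdot)$. The
sets $\{N_P\le m\}$ are algebraic, so $N_P$ is lower semicontinuous. Off the proper
algebraic set $\Delta_P=\{N_P<\max N_P\}$ the roots are locally holomorphic in $z$.
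A continuous path $\gamma:[0,t]\to\CC^{n-1}$ is \emph{admissible} for $P$ if
$N_P\circ\gamma$ is non-decreasing.

\begin{lemma}\label{lembranch}
Along an admissible path there are continuous functions $\zeta_1,\dots,\zeta_d$ on
$[0,t]$, unique up to order, with $P(\gamma(s),w)=\prod_i(w-\zeta_i(s))$. As
$\gamma$ ranges over a compact set of admissible paths, these \emph{branches} are
uniformly bounded and equicontinuous. The unordered $d$-tuple of branches depends
continuously on the admissible path, in the uniform topology.
\end{lemma}

\begin{proof}
The function $N_P\circ\gamma$ is constant on each of finitely many intervals
$[0,s_1],(s_1,s_2],\dots,(s_m,t]$. On each of them the distinct roots move
continuously, keep their multiplicities and never meet. Each has a limit at the
left endpoint, since its cluster set there is connected and finite. So every root
at time $t$ extends backwards in exactly one way. This gives existence and
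uniqueness.

Consider a compact set of paths and let $\varepsilon>0$. On any sufficiently short
time interval the roots stay within $\varepsilon$ of a set of $d$ points, uniformly
in the path. A branch therefore oscillates by at most $2d\varepsilon$ there. The
last assertion follows from the Arzel\`a--Ascoli theorem and uniqueness.
\end{proof}

Now let $E$ be in normal position, and fix the data of Definition \ref{defnormal}.
A path will be called admissible if it is admissible for every $P_j$. Put
$$
\ell_j(r)=\min\{\log^+(1/r),\,2^jd_j\},\qquad
\rho(f,g)=\min\{1,\,\sup_{[0,t]}|f-g|\}.
$$
Let $x=(z,w)\in O_j$, let $\gamma$ be an admissible path with $\gamma(t)=z$, and
let $\zeta_{j,i}$ be the branches of $P_j$ along $\gamma$. By the definition of
$O_j$,
\begin{equation}\label{eqmass}
\sum_i\ell_j(|w-\zeta_{j,i}(t)|)\ge2^jd_j.
\end{equation}
For $f\in C[0,t]$ we define
$$
a_{j,i}(x)=\frac{\ell_j(|w-\zeta_{j,i}(t)|)}{\sum_k\ell_j(|w-\zeta_{j,k}(t)|)},
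\qquad
D_j(\gamma,w,f)=\sum_ia_{j,i}(x)\,\rho(f,\zeta_{j,i}).
$$
If $x\notin O_j$ we put $D_j=0$. By Lemma \ref{lembranch}, $D_j$ is lower
semicontinuous on the set of triples $(\gamma,w,f)$ with $\gamma$ admissible.

\begin{definition}\label{defcont}
Let $\gamma$ be admissible and $x=(\gamma(t),w)\in E$. A function $f\in C[0,t]$ is
\emph{the continuation of $x$ along $\gamma$} if $\sum_jD_j(\gamma,w,f)<\infty$.
\end{definition}

There is at most one such function. Indeed, for large $j$ we have $x\in O_j$, and
then $\rho(f,g)\le D_j(\gamma,w,f)+D_j(\gamma,w,g)$.

\section{Continuation of pluripolar sets}

\begin{lemma}\label{lemadm}
Almost every path of a conformal martingale $Z$ in $\CC^{n-1}$ is admissible.
\end{lemma}

\begin{proof}
Fix $P=P_j$, and suppose that $N_P(Z_s)>N_P(Z_{s'})=m$ with $s<s'$. One of the
finitely many polynomials $q$ defining $\{N_P\le m\}$ then satisfies $q(Z_s)\ne0$
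and $q(Z_{s'})=0$. By Proposition \ref{propM} 2), the probability that such times
exist is zero.
\end{proof}

The idea of the next estimate is this. A branch which has once been far from $W$
contributes a bounded amount, on average, to the sum \eqref{eqmass}. That sum is
very large, so it must come from branches which were close to $W$ all the time.

\begin{proposition}\label{propkey}
Let $(Z,W)$ be a bounded conformal martingale on $[0,t]$ with $|Z|\le R$. Then
$$
\Ex\,D_j(Z,W_t,W)\le2^{-j}\bigl(C_R+\Ex\log^+|W_t|\bigr),
$$
where $C_R=1+\log\bigl(2A(2+R)\bigr)$.
\end{proposition}

\begin{proof}
Assume first that $Z_0\notin\Delta_{P_j}$. Then $Z$ avoids $\Delta_{P_j}$. Number
the branches along $Z$ at time $0$. They are adapted, and locally they are
holomorphic functions of $Z$. Hence each $Y=W-\zeta_{j,i}$ is a bounded conformal
martingale.

For $0<\delta<1$ let $B_\delta$ be the event $\sup_{[0,t]}|Y|\ge\delta$. Let
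$\sigma$ be the first time at which $|Y|\ge\delta$, or $t$ if there is none. Then
$B_\delta\in\mathcal F_\sigma$, and Proposition \ref{propM} 2) gives
$\Ex(1_{B_\delta}\log|Y_t|)\ge\log\delta$. Consequently
$$
\Ex\bigl(1_{B_\delta}\,\ell_j(|Y_t|)\bigr)\le\log(1/\delta)+\Ex\log^+|Y_t|.
$$
Since $\int_0^11_{B_\delta}\,d\delta=\rho(W,\zeta_{j,i})$, integration in $\delta$
yields
$$
\Ex\bigl(\rho(W,\zeta_{j,i})\,\ell_j(|Y_t|)\bigr)
\le1+\log2+\Ex\log^+|W_t|+\Ex\log^+|\zeta_{j,i}(t)|.
$$
Sum over $i$ and divide by $2^jd_j$. By \eqref{eqJensen} and \eqref{eqmass} this
gives the estimate.

In general, choose $b_k\to0$ with $Z_0+b_k\notin\Delta_{P_j}$, and apply the first
case to $(Z+b_k,W)$. Lemma \ref{lemadm}, the lower semicontinuity of $D_j$ and
Fatou's lemma finish the proof.
\end{proof}

The following proposition does not require normal position.

\begin{proposition}\label{prophull}
Let $E$ be an $F_\sigma$ pluripolar subset of a pseudoconvex domain $\Omega$.

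1) If $p\in E^*_\Omega$, some conformal martingale started at $p$ stays in a compact
subset of $\Omega$ and meets $E$ with positive probability.

2) If a conformal martingale $X$ stays in a compact subset of $\Omega$, then almost
surely $X_s\in E^*_\Omega$ whenever $s\le t$ and $X_t\in E$.
\end{proposition}

\begin{proof}
1) By Lemma \ref{lemhull} there are $D\Subset\Omega$, a compact $K\subset E\cap D$,
a number $c>0$ and analytic discs $\phi_k$ in $D$, centered at $p$, such that
$\phi_k$ maps a part of the circle of normalized length at least $c$ into $U_k$.
Compose $\phi_k$ with Brownian motion started at $0$ and stopped on the unit circle,
and parametrize the result by its quadratic variation. We obtain conformal
martingales $X^{(k)}$ in $D$ with quadratic variation $\min(s,\tau_k)$, where
$$
\Ex\,\tau_k\le(\operatorname{diam}D)^2,\qquad
\Prob\bigl(X^{(k)}_{\tau_k}\in U_k\bigr)\ge c.
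$$
Hence $\Prob(X^{(k)}_{t_0}\in U_k)\ge c/2$ for some $t_0$ independent of $k$. The
Burkholder--Davis--Gundy inequality gives
$\Ex|X^{(k)}_s-X^{(k)}_{s'}|^4\le C|s-s'|^2$, so the laws are tight. Let $X$ be a
limit in law of a subsequence. The processes are uniformly bounded, so the
martingale property of the coordinates and of their pairwise products passes to
$X$. Finally, $X$ stays in $\overline D$ and $\Prob(X_{t_0}\in K)\ge c/2$.

2) Let $K\subset E$ be compact, let $q\ge0$ be rational, and put
$\tau=\inf\{s\ge q:X_s\in K\}$. Since $E$ is a countable union of compact sets, it
suffices to show that almost surely on $\{\tau<\infty\}$ we have
$X_s\in E^*_\Omega$ for all $s\le\tau$.

Take a domain $D\Subset\Omega$ containing $K$ and a compact set in which $X$ stays.
Let $M_s=\Prob(\tau<\infty\mid\mathcal F_s)$, chosen right-continuous. Convolve
$\omega(\cdot,U_k,D)$ with a radial kernel of small support. This gives a smooth
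function $\psi$, defined near the range of $X$, such that $-\psi$ is
plurisubharmonic, $0\le\psi\le\omega(\cdot,U_k,D)$, and $\psi=1$ on $K$. As
$\psi(X)$ is a bounded supermartingale, almost surely $\psi(X_s)\ge M_s$ for all
$s\le\tau$. Letting $k\to\infty$, we get $\omega(X_s,K,D)\ge M_s$ for all
$s\le\tau$.

A non-negative martingale stays at $0$ once it vanishes. Therefore, almost surely
on $\{\tau<\infty\}$, we have $M_s>0$ for all $s$. Now apply Lemma \ref{lemhull}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
(1) By stopping, we may assume that $X$ is bounded and consider only $t\le t_0$.
Put
$$
S_t=\sum_jD_j(Z|_{[0,t]},W_t,W|_{[0,t]}).
$$
The sum does not change if the paths are extended as constants to $[t,t_0]$. So
$S_t$ is a Borel function of the path stopped at $t$, and the process $S$ is
optional. For a stopping time $\tau\le t_0$, apply Proposition \ref{propkey} to $X$
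stopped at $\tau$ and sum over $j$. This gives $\Ex S_\tau<\infty$. By the section
theorem, almost surely $S_t<\infty$ for all $t\le t_0$. This is the assertion.

(2) Necessity is Proposition \ref{prophull} 1). The last assertion is Proposition
\ref{prophull} 2), and its case $s=0$ gives sufficiency.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
Take the martingale of Theorem \ref{thmA} (2). On an enlarged probability space
write $Z=\gamma\circ\theta$, where $\gamma$ is a Brownian motion and $\theta$ is a
continuous non-decreasing time change. Consider a typical path with $X_{t'}\in E$,
and put $t=\theta(t')$. The branches along $Z$ are the branches along $\gamma$
composed with $\theta$, and $W$ is a uniform limit of such branches on $[0,t']$.
Hence $W=f\circ\theta$ there, with $f\in C[0,t]$. The numbers $D_j$ are the same for
$(\gamma,f)$ as for $(Z,W)$, so $f$ is the required continuation. If $t$ were $0$,
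we would have $(z_0,w_0)=X_{t'}\in E$.
\end{proof}

\section{Laminarity of pluripolar currents}

Let $T$ be as in Theorem \ref{thmB}, and let $h$ be its logarithmically homogeneous
potential on $\CC^{n+1}$. By \emph{generic coordinates} we mean that
$h(e)>-\infty$. We normalize $h(e)=0$ and put $u=h(1,\cdot)$. Then
$u(z,w)-\log|w|=h(1/w,z/w,1)$, and the mean of this function over $|w|=r$ tends to
$0$ as $r\to\infty$. So the Riesz measure $\mu_z$ of $u(z,\cdot)$ has mass one, and
\eqref{eqpot} holds for every $z$.

The Riesz measure of a subharmonic function does not charge polar subsets of the
set where the function is finite. Hence on $\CC^n$ the current $T$ is carried by
$\{u=-\infty\}$, and therefore by an $F_\sigma$ subset $E$ of this set. By Lemma
\ref{lemnormal}, $E$ is in normal position; we fix the corresponding $P_j$. Let
$\lambda$ be Lebesgue measure on $\CC^{n-1}$. The measure
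$d\mu_z\,d\lambda(z)=\frac1{2\pi}\Delta_wu$ is carried by $E$. Thus for almost every
$z$ we have $(z,w)\in E$ for $\mu_z$-almost every $w$.

\begin{lemma}\label{lemapprox}
There are monic polynomials $Q_k$ of degree $q_k$ and a constant $A'$ such that
$|Q_k(x)|\le(A'(1+|x|))^{q_k}$ and, for almost every $z$, the normalized counting
measures $\mu_{k,z}$ of the roots of $Q_k(z,\cdot)$ converge weakly to $\mu_z$.
\end{lemma}

\begin{proof}
Every closed positive $(1,1)$-current of mass one on $\PP^n$ is a limit of
normalized divisors \cite{De,Gu}. So there are homogeneous polynomials $H_k$ of
degree $q_k$ such that $h_k=q_k^{-1}\log|H_k|\to h$ in $L^1_{\rm loc}$ and almost
everywhere. The $h_k$ are uniformly bounded above on the unit ball.

Since $h(e)$ is the essential upper limit of $h$ at $e$, there are points $y_m\to e$
such that $h(y_m)\to0$ and $\lim_kh_k(y_m)=h(y_m)$. Passing to a subsequence of the
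$H_k$, we get $h_k(y_k)\to0$. Choose linear maps $L_k$ tending to the identity with
$L_ke=y_k$, and put
$$
Q_k(x)=H_k(L_k(1,x))/H_k(y_k).
$$
These polynomials are monic and satisfy the bound. By homogeneity,
$q_k^{-1}\log|Q_k|\to u$ in $L^1_{\rm loc}(\CC^n)$. Along a subsequence the same
convergence holds on almost every vertical line. Take Laplacians on these lines.
No mass is lost, since all the measures are probability measures.
\end{proof}

Fix $t,R>0$. Let $\Prob_z$ be Wiener measure on paths $[0,t]\to\CC^{n-1}$ starting
at $z$, and let $m$ be the restriction of $\int\Prob_z\,d\lambda(z)$ to the paths
contained in $\{|z|<R\}$. This is a finite measure, invariant under time reversal.
Almost every path avoids all the sets $\Delta_{P_j}$ and $\Delta_{Q_k}$.

Theorem \ref{thmA} recovers the past of a martingale from its endpoint. The next
proposition lets us reverse time, and so predict the future from the starting
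point.

\begin{proposition}\label{propTheta}
There is a measure $\Theta$ on pairs $(\gamma,\eta)$, with $\eta\in C[0,t]$, such
that:

1) $\Theta$ is invariant under time reversal;

2) for each $s\in[0,t]$, the pair $(\gamma,\eta(s))$ has distribution
$d\mu_{\gamma(s)}(w)\,dm(\gamma)$;

3) for $\Theta$-almost every pair, $(\gamma(t),\eta(t))\in E$ and $\eta$ is the
continuation of this point along $\gamma$.
\end{proposition}

\begin{proof}
Define $\Theta_k$ by choosing $\gamma$ according to $m$, and then $\eta$ uniformly
among the $q_k$ branches of $Q_k$ along $\gamma$. This measure is invariant under
time reversal. Under $\Theta_k$ the pair $(\gamma,\eta(s))$ has distribution
$d\mu_{k,\gamma(s)}\,dm$. By Lemma \ref{lemapprox} and dominated convergence, this
tends weakly to the distribution in 2).

Let $Z$ be Brownian motion started at a point of $\{|z|<R\}\setminus\Delta_{Q_k}$
and stopped on $\{|z|=R\}$. For each branch $\eta$ of $Q_k$, numbered at time $0$,
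the pair $(Z,\eta)$ is a bounded conformal martingale. Apply Proposition
\ref{propkey}, average over the branches using \eqref{eqJensen} for $Q_k$, and
integrate over the starting point. We obtain
\begin{equation}\label{eqTheta}
\int D_j(\gamma,\eta(t),\eta)\,d\Theta_k\le C2^{-j},
\end{equation}
with $C$ independent of $j$ and $k$.

We claim that the $\Theta_k$ are tight. Since $O_j$ is open and contains $K_j$, the
convergence of the distributions at time $t$ gives
$$
\varepsilon_j:=\limsup_k\Theta_k\{(\gamma(t),\eta(t))\notin O_j\}\to0
\qquad(j\to\infty).
$$
Given $0<\delta<1$, choose a compact set $G$ of admissible paths whose complement
has $m$-measure less than $\delta$. By Lemma \ref{lembranch}, the branches of $P_j$
along paths of $G$ form a relatively compact set $\mathcal B_j\subset C[0,t]$. By
\eqref{eqTheta},
$$
\limsup_k\Theta_k\{\gamma\in G,\ \operatorname{dist}(\eta,\mathcal B_j)>\delta\}
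\le\varepsilon_j+C2^{-j}/\delta,
$$
which is less than $\delta$ for large $j$. So for every $\delta$ there is a compact
set whose closed $\delta$-neighborhood carries all but $2\delta$ of the mass of
$\Theta_k$ for all large $k$. In a complete separable metric space this implies
tightness.

Let $\Theta$ be a weak limit of a subsequence. It satisfies 1) and 2), and 2) gives
$(\gamma(t),\eta(t))\in E$ almost everywhere. All our measures are carried by the
pairs with $\gamma$ admissible, where $D_j$ is lower semicontinuous. Hence
\eqref{eqTheta} holds for $\Theta$. Summing over $j$ gives 3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
For $z_0\notin\bigcup_j\Delta_{P_j}$, let $\zeta_{j,i}$ now denote the germs at
$z_0$ of the roots of $P_j$. Combine 1) and 3) of Proposition \ref{propTheta}. For
$\Theta$-almost every pair, the \emph{initial} point
$(z_0,\xi)=(\gamma(0),\eta(0))$ belongs to $E$, and
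\begin{equation}\label{eqforward}
\sum_j\sum_ia_{j,i}(z_0,\xi)\,\rho(\eta,\zeta_{j,i}^\gamma)<\infty.
\end{equation}
Here the finitely many $j$ with $(z_0,\xi)\notin O_j$ are omitted. Condition
\eqref{eqforward} determines $\eta$ from $(\gamma,\xi)$. We write
$\eta=f_\xi(\gamma,\cdot)$; this is a Borel function by the Lusin--Souslin theorem.
By 2) with $s=0$, it is defined almost everywhere for
$d\mu_{\gamma(0)}(\xi)\,dm(\gamma)$, and $\Theta$ is the image of that measure.

Let $t$ and $R$ run through the positive integers. By uniqueness the functions so
obtained are compatible. Thus for almost every $z_0$, for $\mu_{z_0}$-almost every
$\xi$ and for almost every Brownian path from $z_0$, the function
$f_\xi(\gamma,\cdot)$ is defined on $[0,\infty)$, starts at $\xi$, and satisfies
\eqref{eqforward} on every $[0,t]$.

Fix such $z_0$ and $\xi$. Choose indices $i_j$ independently at random, with
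probabilities $a_{j,i}(z_0,\xi)$. These probabilities do not depend on $\gamma$. By
\eqref{eqforward} and Fubini's theorem, for almost every choice we have
$\zeta_{j,i_j}^\gamma\to f_\xi(\gamma,\cdot)$ locally uniformly, for almost every
$\gamma$. Hence $f_\xi$ is pathwise holomorphic.

(1) By Proposition \ref{propTheta} 2), for almost every $z_0$ and almost every
$\gamma$ from $z_0$, we have
\begin{equation}\label{eqpush}
\int\chi(f_\xi(\gamma,s))\,d\mu_{z_0}(\xi)=\int\chi\,d\mu_{\gamma(s)}
\end{equation}
for all rational $s$ and all $\chi$ in a countable dense set of real test functions.
The left side is continuous in $s$. Next,
$$
\int\chi\,d\mu_z=\frac1{2\pi}\int u(z,\cdot)(\Delta\chi)^+
-\frac1{2\pi}\int u(z,\cdot)(\Delta\chi)^-,
$$
with integrals taken against area. Both terms are plurisubharmonic in $z$, and they
are bounded below by \eqref{eqpot}. By Proposition \ref{propM} 5), the right side of
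\eqref{eqpush} is also almost surely continuous in $s$. So \eqref{eqpush} holds for
all $s$.

(2) The difference $f_\xi-f_{\xi'}$ is pathwise holomorphic. It is therefore a
conformal martingale started at $\xi-\xi'\ne0$, and Proposition \ref{propM} 2)
applies.

(3) Fix an integer $t>0$. The law of $\gamma(t)$ is absolutely continuous, so
$(\gamma(t),g_\alpha(\gamma,t))\in E$ for almost every $(\alpha,\gamma)$. Apply
Theorem \ref{thmA} (1), whose proof used only the normal position of $E$, to the
conformal martingale $(\gamma,g_\alpha)$. It shows that
$g_\alpha(\gamma,\cdot)|_{[0,t]}$ is the continuation of its endpoint. Hence, for
almost every $\gamma$, the distribution of $g_\alpha(\gamma,\cdot)|_{[0,t]}$ under
$\kappa$ is the image of $\mu_{\gamma(t)}$ under continuation along $\gamma$.

The same holds for the family $(f_\xi)$, so the two distributions on $C[0,t]$
coincide. The second is carried by the functions $\eta$ satisfying
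$\eta=f_{\eta(0)}(\gamma,\cdot)$ on $[0,t]$, and hence so is the first. Since $t$ is
arbitrary, Fubini's theorem gives (3).
\end{proof}

\section{A Wermer-type example}

We first illustrate Theorem \ref{thmB} by a series in the spirit of \cite{We}.

\begin{example}
Let $\{a_j\}$ be dense in the unit disc, and let $c_j=\exp(-4^j)$. Let $\mu_z$ be the
distribution of
\begin{equation}\label{eqW}
\sum_{j\ge1}\pm c_j\sqrt{z-a_j}
\end{equation}
with independent fair signs. The $k$th partial sums are the roots of a monic
polynomial of degree $2^k$. The normalized divisors of these polynomials converge to
a closed positive current $T$ on $\PP^2$ with potential \eqref{eqpot}.

If $w\in\operatorname{supp}\mu_z$, the disc of radius $C(z)c_{k+1}$ about $w$ has
$\mu_z$-measure at least $2^{-k}$. So $u(z,w)\le C'(z)-2^{-k}4^{k+1}$ for all $k$,
and $T$ is carried by a pluripolar set. The series \eqref{eqW}, with all choices of
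signs at $z_0$, form a family as in Theorem \ref{thmB} (3). They are therefore the
leaves $f_\xi$ of $T$, and $T$ has no other decomposition of this kind. Their branch
points are dense in the unit disc.
\end{example}

Pluripolarity is essential in Theorem \ref{thmB}. The Fubini--Study form on $\PP^2$
is the average of the lines $w=az+b$. This gives a family as in (3) in which the
value at $z_0$ does not determine the function. Averaging the unitary images of a
smooth conic gives another such family.

For Theorem \ref{thmA} more is true: among compact sets, only the pluripolar ones
admit any rule of continuation.

\begin{proposition}
Let $K\subset\CC^n$ be compact and non-pluripolar. For some $t>0$ there is no Borel
map $\Lambda$ such that every conformal martingale $X=(Z,W)$ satisfies
$W_0=\Lambda(Z|_{[0,t]},W_t)$ almost surely on $\{X_t\in K\}$.
\end{proposition}

\begin{proof}
Let $V=\{0\}\times\{|w|\le1\}$, and let $D$ be a ball containing $K\cup V$. Since $K$
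is non-pluripolar, Theorem \ref{thmLP} 1) gives $\omega(\cdot,K,D)>c$ on $V$ for some
$c>0$. Run Brownian motion in $V$, stopped on the boundary circle, from $w=0$ and
from $w=1/2$. The two laws $\kappa,\kappa'$ at time $1$ are mutually absolutely
continuous.

The proof of Proposition \ref{prophull} 1) also works with initial law $\kappa$,
because for each $k$ small translates of finitely many discs serve all centers in
$V$. It gives a conformal martingale with initial law $\kappa$ which lies in $K$ at
some time $t_0$ with positive probability. Condition it on its starting point, and
append it to each of the two vertical motions at time $1$.

We obtain two conformal martingales for which, with $t=1+t_0$, the laws of
$(Z|_{[0,t]},W_t)$ are mutually absolutely continuous. Their values of $W_0$ differ,
so $\Lambda$ cannot exist.
\end{proof}

\section{Concluding remarks and open questions}

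The hull of a connected $F_\sigma$ pluripolar set is connected \cite{EW03}. Problem 2
of \cite{EE} asks whether the hull of a finely holomorphic graph is path connected.

\begin{corollary}
If $E$ is a path connected $F_\sigma$ pluripolar set, then $E^*_{\CC^n}$ is path
connected. The same holds for the hull of the graph of a finely holomorphic function
on a fine domain.
\end{corollary}

\begin{proof}
By Proposition \ref{prophull}, every point of the hull is joined to $E$ by a path in
the hull. A finely holomorphic function is continuous on some compact fine
neighborhood, and such a neighborhood contains a circle. By Theorem \ref{thmEEW}, the
graph over this circle has the same hull as the whole graph.
\end{proof}

Coman, Levenberg and Poletsky \cite{CLP} showed that pluripolarity cannot be tested
on analytic curves. Problem 3 of \cite{EEW} asks whether it can be tested on finely
holomorphic curves. The answer is again negative.

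\begin{proposition}
There is a non-pluripolar compact set $K\subset\CC^2$ such that $f^{-1}(K)$ is polar
for every non-constant finely holomorphic map $f$ from a fine domain to $\CC^2$.
\end{proposition}

\begin{proof}
For plurisubharmonic $v$ put $M(x,r)=\sup_{B(x,r)}v$ and $b(x,r)=M(x,4r)-M(x,r)$.
As $M$ is convex in $\log r$, $b$ is non-decreasing in $r$. Let $\{s_l\}$ be a dense
sequence in the unit ball with no three points on a complex line.

The plurisubharmonic functions $v\le0$ on $B(0,4)$ with $M(0,1)\ge-1$ form a compact
family in $L^1_{\rm loc}$. By Hartogs' lemma, $M(s_l,r)$ depends continuously on $v$
for small $r$. Each such $v$ has $b(s_l,r)<1/4$ for some $l$ and some small $r$.
Otherwise its Lelong number would be positive on the whole unit ball, by upper
semicontinuity. By compactness there are a finite set $S\subset\{s_l\}$ and
$r_0<1/2$ such that every such $v$ has $b(s,r_0)<1/4$ for some $s\in S$. Put
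$$
\delta_j=r_0^{3^j},\qquad
K=\Bigl\{\sum_{j\ge0}\delta_j\sigma_j:\sigma_j\in S\Bigr\}.
$$

Let $v\not\equiv-\infty$ be plurisubharmonic on $\CC^2$, and put $x_0=0$. By scaling
we can choose $x_{j+1}\in x_j+\delta_jS$ so that $b_j=b(x_j,\delta_j)$ satisfies
$b_{j+1}\le b_j/4$. (If $b_j=0$, then $v$ is constant on $B(x_j,4\delta_j)$ and any
choice will do.) We have
$$
B(x_j,\delta_j)\subset B(x_{j+1},2\delta_j)\subset B(x_{j+1},3\delta_j)
\subset B(x_j,4\delta_j),
$$
so convexity gives
$$
M(x_{j+1},\delta_{j+1})\ge M(x_j,\delta_j)
-b_j\,\frac{\log(2\delta_j/\delta_{j+1})}{\log(3/2)}.
$$
The subtracted terms are $O((3/4)^j)$. By upper semicontinuity, $v$ is finite at
$\lim x_j\in K$. Thus $K$ is not pluripolar.

Now let $f$ be as in the statement. Its fine derivative vanishes on at most a
countable set. Every other point has a compact fine neighborhood $L$ on which $f$
agrees with a $C^1$ map whose differential is complex linear on $L$; see \cite{Fu}
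for both facts. Shrinking $L$, we may assume that $f|_L$ is bi-Lipschitz.

Fixing $\sigma_0,\dots,\sigma_{j-1}$ defines a piece of $K$ of diameter
$O(\delta_j)$. The part of $f(L)$ in this piece lies within $o(\delta_j)$ of a complex
line, uniformly over the pieces. So for large $j$ at most two values of $\sigma_j$
occur in it. Hence $L\cap f^{-1}(K)$ is covered by $O(2^j)$ sets of diameter
$O(\delta_j)$. Since $2^j/\log(1/\delta_j)\to0$, it has logarithmic measure zero and
is polar. By the quasi-Lindel\"of property \cite{Do}, countably many sets $L$ cover
the fine domain up to a polar set. This completes the proof.
\end{proof}

Theorem \ref{thmA} does not produce finely holomorphic curves, and by \cite{EE} it
cannot do so in this generality. We have not studied here when the continuation is
finely holomorphic. We end with two further questions.

\medskip
\noindent\textbf{Problem 1.} Our proof of Theorem \ref{thmB} uses approximation by
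algebraic hypersurfaces. Does the theorem hold locally on any complex manifold, with
leaves defined until they exit a coordinate ball?

\medskip
\noindent\textbf{Problem 2.} Dujardin \cite{Du} constructed currents with continuous
potential and $T\wedge T=0$ whose supports contain no analytic disc. Is every closed
positive current in the bidisc with continuous potential and $T\wedge T=0$ locally an
average of disjoint pathwise holomorphic graphs?

\begin{thebibliography}{99}

\bibitem{BEGZ} Boucksom, S., Eyssidieux, P., Guedj, V., Zeriahi, A.: Monge--Amp\`ere
equations in big cohomology classes, {\em Acta Math.} {\bf 205} (2010), 199--262.

\bibitem{BS} Bu, S., Schachermayer, W.: Approximation of Jensen measures by image
measures under holomorphic functions and applications, {\em Trans. Amer. Math. Soc.}
{\bf 331} (1992), 585--608.

\bibitem{CLP} Coman, D., Levenberg, N., Poletsky, E. A.: Smooth submanifolds
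intersecting any analytic curve in a discrete set, {\em Math. Ann.} {\bf 332} (2005),
55--65.

\bibitem{DG} Debiard, A., Gaveau, B.: Potentiel fin et alg\`ebres de fonctions
analytiques I, {\em J. Funct. Anal.} {\bf 16} (1974), 289--304.

\bibitem{De} Demailly, J.-P.: Courants positifs extr\'emaux et conjecture de Hodge,
{\em Invent. Math.} {\bf 69} (1982), 347--374.

\bibitem{Do} Doob, J. L.: {\em Classical Potential Theory and Its Probabilistic
Counterpart}, Springer, 1984.

\bibitem{Du} Dujardin, R.: Wermer examples and currents, arXiv:0904.4179.

\bibitem{DS} Duval, J., Sibony, N.: Polynomial convexity, rational convexity, and
currents, {\em Duke Math. J.} {\bf 79} (1995), 487--513.

\bibitem{EEW} Edigarian, A., El Marzguioui, S., Wiegerinck, J.: The image of a finely
holomorphic map is pluripolar, arXiv:math/0701136.

\bibitem{EW03} Edigarian, A., Wiegerinck, J.: The pluripolar hull of the graph of a
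holomorphic function with polar singularities, {\em Indiana Univ. Math. J.} {\bf 52}
(2003), 1663--1680.

\bibitem{EW04} Edigarian, A., Wiegerinck, J.: Determination of the pluripolar hull of
graphs of certain holomorphic functions, {\em Ann. Inst. Fourier} {\bf 54} (2004),
2085--2104.

\bibitem{EE} Edlund, T., El Marzguioui, S.: Pluripolar hulls and fine analytic
structure, arXiv:0709.2102.

\bibitem{EJ} Edlund, T., J\"oricke, B.: The pluripolar hull of a graph and fine
analytic continuation, {\em Ark. Mat.} {\bf 44} (2006), 39--60.

\bibitem{Fu} Fuglede, B.: Sur les fonctions finement holomorphes, {\em Ann. Inst.
Fourier} {\bf 31}, no. 4 (1981), 57--88.

\bibitem{FO} Fukushima, M., Okada, M.: On Dirichlet forms for plurisubharmonic
functions, {\em Acta Math.} {\bf 159} (1987), 171--213.

\bibitem{Gu} Guedj, V.: Approximation of currents on complex manifolds, {\em Math.
Ann.} {\bf 313} (1999), 437--474.

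\bibitem{Jo} Josefson, B.: On the equivalence between locally polar and globally polar
sets for plurisubharmonic functions on $\CC^n$, {\em Ark. Mat.} {\bf 16} (1978),
109--115.

\bibitem{Kl} Klimek, M.: {\em Pluripotential Theory}, Clarendon Press, Oxford, 1991.

\bibitem{Le} Levenberg, N.: On an example of Wermer, {\em Ark. Mat.} {\bf 26} (1988),
155--163.

\bibitem{LP} Levenberg, N., Poletsky, E. A.: Pluripolar hulls, {\em Michigan Math. J.}
{\bf 46} (1999), 151--162.

\bibitem{Ly} Lyons, T. J.: Finely holomorphic functions, {\em J. Funct. Anal.}
{\bf 37} (1980), 1--18.

\bibitem{Mc} McCleerey, N.: Plurisupported currents on compact K\"ahler manifolds,
arXiv:2106.12017.

\bibitem{Po} Poletsky, E. A.: Holomorphic currents, {\em Indiana Univ. Math. J.}
{\bf 42} (1993), 85--144.

\bibitem{RY} Revuz, D., Yor, M.: {\em Continuous Martingales and Brownian Motion},
3rd ed., Springer, 1999.

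\bibitem{Siu} Siu, Y.-T.: Analyticity of sets associated to Lelong numbers and the
extension of closed positive currents, {\em Invent. Math.} {\bf 27} (1974), 53--156.

\bibitem{We} Wermer, J.: Polynomially convex hulls and analyticity, {\em Ark. Mat.}
{\bf 20} (1982), 129--135.

\bibitem{Wi} Wiegerinck, J.: Pluripolar hulls and fine holomorphy, arXiv:2207.08172.

\bibitem{Ya} Yamaguchi, H.: Sur une uniformit\'e des surfaces constantes d'une
fonction enti\`ere de deux variables complexes, {\em J. Math. Kyoto Univ.} {\bf 13}
(1973), 417--433.

\end{thebibliography}
\end{document}
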